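\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\allowdisplaybreaks[3]

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lec}{\lesssim}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ti}{\widetilde}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\title[Quasilinear Schr\"odinger equations in the energy space]{Global well-posedness in the energy space for one-dimensional quasilinear Schr\"odinger equations by normal form approach}
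\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a class of Hamiltonian quasilinear Schr\"odinger equations on the line is well-posed in the energy space $H^1$ for data of arbitrary size.
The solutions are global whenever mass and energy control the amplitude, as they do for the superfluid film equation and the relativistic laser equation.
Earlier local results required $H^s$ with $s>1$, and earlier global results required small data.
The proof combines a change of the space variable, a gauge transform, and one normal form reduction.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the quasilinear Schr\"odinger equation
\begin{equation}\label{QS}
i\p_tu+\p_x^2u+\Big(K(\rho)\p_x^2\rho+\frac12K'(\rho)(\p_x\rho)^2+g(\rho)\Big)u=0,\qquad \rho:=|u|^2,
\end{equation}
for a complex-valued function $u(t,x)$, $x\in\R$, with initial condition
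\begin{equation}\label{QS-id}
u|_{t=0}=u_0.
\end{equation}
Here $K,g\in C^\infty([0,\infty);\R)$. We always assume the nondegeneracy condition
\begin{equation}\label{ell}
1+2\rho K(\rho)>0\quad(\rho\ge0),\qquad\text{and put}\quad a(\rho):=\sqrt{1+2\rho K(\rho)}.
\end{equation}
For $K=\kappa (h')^2$ the quasilinear term takes the familiar form $\kappa h'(\rho)\p_x^2[h(\rho)]u$.
A positive constant $K$ gives the superfluid film equation \cite{Ku81}. The choice
\begin{equation}\label{laser}
K(\rho)=-\frac1{2(1+\rho)},\qquad g(\rho)=1-\frac1{\sqrt{1+\rho}}
\end{equation}
gives the equation for the relativistic self-channeling of a laser pulse in a plasma \cite{dBHS97}.
With $G(\rho):=\int_0^\rho g$, smooth solutions conserve the mass $\|u\|_{L^2}^2$ and the energy
\[ E(u):=\int_\R\Big(|\p_xu|^2+\frac12K(\rho)(\p_x\rho)^2-G(\rho)\Big)dx, \]
so the energy space is $H^1=H^1(\R;\mathbb{C})$.

We fix some terminology.
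If $u\in C(I;H^1)$ for an interval $I$, then all terms of \eqref{QS} except $\p_tu$ belong to $C(I;H^{-1})$, and we call $u$ a \emph{solution} if \eqref{QS} holds in the sense of distributions.
A solution is \emph{smooth} if it belongs to $C(I;H^\infty)$, where $H^\infty:=\bigcap_kH^k$.
Well-posedness means existence, uniqueness in a specified class, and continuous dependence on $u_0$.

Let us review what is known about \eqref{QS}--\eqref{QS-id}.
Local well-posedness for large data of high regularity was obtained for equations of this type by de~Bouard, Hayashi and Saut \cite{dBHS97}, Poppenberg \cite{P01}, Colin \cite{C02}, and Colin, Jeanjean and Squassina \cite{CJS10}.
General quasilinear equations were treated by Lim and Ponce \cite{LP02} and by Kenig, Ponce and Vega \cite{KPV04}; see also \cite{BDD06} for the related Korteweg models.
Marzuola, Metcalfe and Tataru \cite{MMT21} lowered the regularity for large data, to $H^s$ with $s>2$ in the case of cubic equations on the line.
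The closest result to ours is due to Ifrim and Tataru \cite{IT23}.
For one-dimensional cubic quasilinear flows they proved local well-posedness for small data in $H^s$, $s>1$, and global existence for small data under a defocusing condition.
None of these results reaches $H^1$, so the conservation laws cannot be used to continue the solutions; this gap is discussed in \cite{CJS10}.
To our knowledge, both well-posedness in the energy space and global existence for large data, even smooth ones, have remained open for the two models above.

We approach these questions by the scheme that Kishimoto \cite{K19} used for unconditional uniqueness of the periodic Benjamin-Ono equation.
First, a gauge transform in the spirit of Hayashi and Ozawa \cite{HO94} and Tao \cite{T04} removes the interactions in which a derivative falls on a high-frequency factor.
Then the non-resonant terms that survive are integrated by parts in time, as in the normal form method of Babin, Ilyin and Titi \cite{BIT11}.
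A related combination appears in \cite{IT19}.
For \eqref{QS} we carry out both steps exactly, in physical space, after flattening the principal part.
We apply them to the \emph{linearized} equation, which is also the central object in \cite{IT23}, and obtain an $L^2$ bound that depends only on the $H^1$ norm of the underlying solution.

Our results are the following.

\begin{thm}\label{thm:local}
For every $R>0$ there is $T>0$ such that, for each $u_0$ with $\|u_0\|_{H^1}\le R$, the problem \eqref{QS}--\eqref{QS-id} has a solution $u\in C([-T,T];H^1)$ with $\p_xu\in L^4([-T,T]\times\R)$. Moreover:
\begin{itemize}
\item[(i)] On any compact time interval containing $0$, the solution is unique in the class of $u\in C_tH^1_x$ with $\p_xu\in L^2_tL^4_x$.
\item[(ii)] Mass and energy are conserved, and $u$ is smooth if $u_0\in H^\infty$.
\item[(iii)] The map $u_0\mapsto u$ is continuous from this ball of $H^1$ to $C([-T,T];H^1)$, and any two such solutions satisfy
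\[ \sup_{|t|\le T}\|u(t)-\ti u(t)\|_{L^2}\le C(R)\|u_0-\ti u_0\|_{L^2}. \]
\end{itemize}
\end{thm}

\begin{thm}\label{thm:global}
Put $\alpha(\rho):=\int_0^\rho a$ and assume that
\begin{equation}\label{coercive}
\lim_{\rho\to\infty}\alpha(\rho)=\infty,\qquad \limsup_{\rho\to\infty}\frac{G(\rho)}{\rho\,\alpha(\rho)^2}\le0.
\end{equation}
Then, for every $u_0\in H^1$, the solution of Theorem~\ref{thm:local} extends to all $t\in\R$ and is bounded in $H^1$.
In particular, every $u_0\in H^\infty$ generates a global smooth solution.
\end{thm}

\begin{rem}
Condition \eqref{coercive} holds for the laser equation \eqref{laser}, since $\alpha(\rho)\sim2\sqrt\rho$ and $G(\rho)\le\rho$.
For the superfluid film equation it holds whenever $\limsup G(\rho)/\rho^4\le0$.
This covers every $g\le0$, and $g(\rho)=\rho^{p-1}$ with $p<4$ as long as $g$ is smooth.
For $K=0$ it is the usual mass-subcritical condition.
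\end{rem}

\begin{rem}
By the Sobolev embedding, (i) gives unconditional uniqueness in $C_tH^{5/4}_x$.
We do not know whether the auxiliary condition in (i) can be dropped in $C_tH^1_x$.
Our proof relies on local smoothing and on the decay of $u$ at infinity, so it does not cover periodic data or a nonzero background.
\end{rem}

The article is organized as follows.
Section~\ref{sec:gauge} reduces \eqref{QS} to a cubic Schr\"odinger equation with a real, nonlocal transport term.
In Section~\ref{sec:linear} we prove bilinear and $L^4$ estimates in the presence of this term, with no loss of derivatives.
Section~\ref{sec:multi} contains the normal form reduction and the bound for the linearized equation.
The theorems are deduced in Section~\ref{sec:proof}.

We close with some notation.
We write $C_IH^k:=C(I;H^k)$. The spaces $L^pL^r$ and $L^p_{t,y}$ are taken over $I\times\R$, with the time variable outside.
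The symbol $f^*$ stands for either $f$ or $\bar f$, $\p_y^{-1}:=\int_{-\infty}^y$, and $\cM$ is the Hardy--Littlewood maximal operator in space.
The letters $M,N$ denote numbers in $\{1,2,4,\dots\}$.
Let $D:=-i\p_y$, and fix an even $\vp_0\in C_c^\infty([-2,2])$ equal to $1$ on $[-1,1]$.
We put $P_{\le N}:=\vp_0(D/N)$, and $P_N:=P_{\le N}-P_{\le N/2}$ for $N\ge2$.

\section{Gauge transform}\label{sec:gauge}

\subsection{Smooth solutions}
We first remove the term containing $\p_x^2\bar u$. Define
\[ \Lambda(\rho):=\int_0^\rho\frac{a(s)-1}{2s}\,ds,\qquad z:=e^{\Lambda(\rho)}u. \]
Since $\frac{d}{d\rho}(\rho e^{2\Lambda})=ae^{2\Lambda}>0$, the map $u\mapsto z$ is a diffeomorphism of $\mathbb{C}$ onto a disc (or onto $\mathbb{C}$), with Jacobian $ae^{2\Lambda}$.
In Sections~\ref{sec:gauge}--\ref{sec:multi} we regard $a,g,\Lambda$ as smooth real functions of $|z|^2$, and a prime denotes differentiation in $|z|^2$.

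The identity $\frac{d\Lambda}{d\rho}+\rho\big(\frac{d\Lambda}{d\rho}\big)^2=\frac K2$ gives
\begin{equation}\label{kinetic}
|u_x|^2+\tfrac12K\rho_x^2=e^{-2\Lambda}|z_x|^2.
\end{equation}
Equation \eqref{QS} is $iu_t=\delta E/\delta\bar u$. It therefore becomes $iz_t=ae^{2\Lambda}\,\delta E/\delta\bar z$, that is,
\begin{equation}\label{eq_z}
z_t=ia\big(z_{xx}+\gamma\bar zz_x^2\big)+igz,\qquad \gamma:=-2\Lambda'.
\end{equation}
The next lemma is classical (cf.\ \cite{P01,LP02,MMT21}). We recall the argument in the form we need.

\begin{lem}\label{lem:smooth}
\emph{(i)} Every $u_0\in H^\infty$ generates a unique maximal smooth solution. If its lifespan has a finite endpoint, then some $H^k$ norm is unbounded near that endpoint.

\emph{(ii)} Two smooth solutions on a compact interval $I\ni0$ satisfy
\[ \|z-\ti z\|_{C_IH^k}\le C\|z(0)-\ti z(0)\|_{H^k}\qquad(k\ge0), \]
where $C$ depends on $k$, $|I|$ and the $C_IH^{k+3}$ norms of $u$ and $\ti u$.
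\end{lem}

\begin{proof}
Suppose that $Z_t=(i+\ep)a(Z_{xx}+cZ_x)+F$ with $0\le\ep\le1$, and put $\nu:=a^{-1}\exp\int_{-\infty}^x\re c$. Then
\[ \int\nu a\bar Z(Z_{xx}+cZ_x)\,dx=-\int\nu a|Z_x|^2dx+i\int\nu a(\im c)\bar ZZ_x\,dx. \]
One more integration by parts gives
\begin{equation}\label{weighted}
\frac{d}{dt}\int\nu|Z|^2dx\le C\big(\|Z\|_{L^2}+\|F\|_{L^2}\big)\|Z\|_{L^2},
\end{equation}
where $C$ depends only on the $L^\infty$ norms of $a^{\pm1},\nu^{\pm1},\nu_t,c,c_x$.

For existence, replace $ia$ in \eqref{eq_z} by $(i+\ep)a$, which gives a parabolic equation.
Apply \eqref{weighted} to $Z=\p_x^kz$, $k\ge3$.
Here $c=ka_x/a+2\gamma\bar zz_x$ and $\nu=a^{k-1}e^{-2\Lambda}$.
As long as $z$ stays in a compact subset of the disc, the Gagliardo--Nirenberg inequality gives $\|F\|_{L^2}\le C(\|z\|_{H^3})\|z\|_{H^k}$.
Thus all $H^k$ norms are bounded on an interval independent of $\ep$, and we may let $\ep\to0$.
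Negative times are covered by the symmetry $z(t)\mapsto\bar z(-t)$.
A solution bounded in every $H^k$ has a limit in $H^\infty$ at a finite endpoint, and can then be continued.

For (ii) and uniqueness, apply \eqref{weighted} with $\ep=0$ to $Z=\p_x^j(z-\ti z)$, $j\le k$.
Now $c=ja_x/a+\gamma\bar z(z_x+\ti z_x)$ and $\|F\|_{L^2}\le C\|z-\ti z\|_{H^j}$.
The functions $\nu^{\pm1}$ and $\nu_t$ are bounded because $\gamma\bar z(z_x+\ti z_x)$ and its time derivative are integrable in $x$.
\end{proof}

From here to the end of Section~\ref{sec:multi}, $u$ is a smooth solution on a compact interval $I$ with
\begin{equation}\label{standing}
|I|\le1,\qquad \|u\|_{C_IH^1}\le R.
\end{equation}
Constants implicit in $\lec$, $\sim$ and $O(\cdot)$ depend only on $R,K,g$ and on the cutoff functions involved.

\subsection{Change of the space variable}
We flatten the principal part by a standard device (see, e.g., \cite{HM22,IT23}). Put
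\[ \sigma:=a^{-1/2},\qquad b:=2\sigma'/\sigma,\qquad y:=x+\int_{-\infty}^x(\sigma-1)\,dx'. \]
Note that $\sigma\sim1$, that $\sigma-1=O(|z|^2)$ is integrable, and that $\p\sigma=\sigma b\re(\bar z\,\p z)$ for any derivative $\p$.
By \eqref{eq_z},
\begin{align*}
\p_t\sigma&=-\sigma^{-1}b\im\big[\bar zz_{xx}+\gamma(\bar zz_x)^2\big]\\
&=-\p_x\big[\sigma^{-1}b\im(\bar zz_x)\big]+\sigma^{-1}\lambda\im\big[(\bar zz_x)^2\big],\qquad \lambda:=\sigma(b/\sigma)'-b\gamma.
\end{align*}
Hence, with $q:=z_y=\sigma^{-1}z_x$,
\begin{equation}\label{def_B}
y_t=-b\im(\bar zq)+B,\qquad B:=\p_y^{-1}\big(\lambda\im[(\bar zq)^2]\big).
\end{equation}
The factor $\bar z^2$ in $B$ comes from the phase invariance of \eqref{QS}, and it will be essential.

We now take $(t,y)$ as independent variables and write
\[ \cD:=\p_t+B\p_y,\qquad \cS:=\cD-i\p_y^2. \]
Since $az_{xx}=q_y+b\re(\bar zq)q$, equation \eqref{eq_z} becomes
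\begin{equation}\label{eq_zy}
\cS z=i\big(\gamma\bar zq^2+bz|q|^2+gz\big).
\end{equation}
We shall often use the identities
\[ \p_y\cD f=\cD f_y+B_yf_y,\qquad \cS(f_1f_2)=f_1\cS f_2+f_2\cS f_1-2i\,\p_yf_1\,\p_yf_2. \]

\subsection{The gauge}

\begin{defn}
We define the gauge transform $w$ of $q$ by
\[ \Theta:=\p_y^{-1}\big(\gamma\bar zq+\tfrac12bz\bar q\big),\qquad w:=e^\Theta q. \]
\end{defn}

The function $\Theta$ is complex-valued, but $|\Theta|\lec\|z\|_{L^2}\|q\|_{L^2}\lec1$. Therefore
\begin{equation}\label{bd_B}
|w|\sim|q|,\qquad |B_y|\lec|z|^2|w|^2,\qquad |B|\lec1.
\end{equation}

\begin{lem}\label{lem:gauge}
For any smooth $f$ we have
\begin{equation}\label{conj}
e^{-\Theta}\cS(e^\Theta f)=\cS f-2i\Theta_yf_y-ibz\bar q_yf+(A+V)f.
\end{equation}
Here $V$ and $A_y$ are smooth functions of $(z,q)$, $A=\p_y^{-1}A_y$, and
\[ |V|\lec1+|q|^2,\qquad |A_y|\lec|q|^3+|z||q|. \]
Moreover,
\begin{equation}\label{eq_w}
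\cS w=Aw+e^\Theta\mathcal P(z,q)
\end{equation}
with a smooth function $\mathcal P$ satisfying $|\mathcal P(z,q)|\lec(1+|q|^2)|q|$.
\end{lem}

\begin{proof}
Write $\Theta_y=\theta_1q+\theta_2\bar q$ with $\theta_1=\gamma\bar z$ and $\theta_2=\frac12bz$, and put $\vartheta:=\p_{\bar z}\theta_1-\p_z\theta_2$.
Since $\cD q=\p_y\cD z-B_yq$,
\[ \p_y\cD\Theta=\p_y\big(\theta_1\cD z+\theta_2\overline{\cD z}\big)+\vartheta\big(q\,\overline{\cD z}-\bar q\,\cD z\big). \]
By \eqref{eq_zy}, the last bracket equals $-i\p_y|q|^2+O(|q|^3+|z||q|)$.
Integrating from $-\infty$, we obtain
\[ \cD\Theta=\theta_1\cD z+\theta_2\overline{\cD z}-i\vartheta|q|^2+A=i\theta_1q_y-i\theta_2\bar q_y+A+O(1+|q|^2), \]
with $A$ as in the statement.
Since $\Theta_{yy}=\theta_1q_y+\theta_2\bar q_y+O(|q|^2)$, it follows that
\[ \cS\Theta=-ibz\bar q_y+A+O(1+|q|^2). \]
All the error terms are smooth functions of $(z,q)$.
This proves \eqref{conj}, because
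\[ e^{-\Theta}\cS(e^\Theta f)=\cS f-2i\Theta_yf_y+(\cS\Theta-i\Theta_y^2)f. \]
Differentiating \eqref{eq_zy} gives
\begin{equation}\label{eq_q}
\cS q=2i\Theta_yq_y+ibzq\bar q_y+O\big((1+|q|^2)|q|\big).
\end{equation}
Thus all terms containing $q_y$ or $\bar q_y$ cancel in \eqref{conj} when $f=q$, which yields \eqref{eq_w}.
\end{proof}

We record that
\begin{equation}\label{bd_A}
\|A\|_{L^1L^\infty}\lec|I|+|I|^{1/2}\|w\|_{L^4_{t,y}}^2.
\end{equation}
As a first application of \eqref{eq_w}, the $H^2$ norm controls all higher norms.

\begin{lem}\label{lem:high}
For $k\ge3$ and $t_0\in I$, the norm $\|u\|_{C_IH^k}$ is bounded in terms of $k$, $\|u\|_{C_IH^2}$ and $\|u(t_0)\|_{H^k}$.
\end{lem}

\begin{proof}
Since $\p_x=\sigma\p_y$, a bound on $u$ in $H^{j+1}_x$ is equivalent to a bound on $q$ in $H^j_y$.
Suppose that $q$ is bounded in $C_IH^{j-1}$ for some $j\ge2$.
Then $q$ and $B_y$ are bounded functions, and multiplication by $A$ or $e^{\pm\Theta}$ is bounded on $H^j$. Moreover,
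\[ \|\mathcal P(z,q)\|_{H^j}+\|B_y\|_{H^j}\le C(1+\|w\|_{H^j}). \]
By the Gagliardo--Nirenberg inequality,
\[ \|[\p_y^j,B]w_y\|_{L^2}\le C\big(\|B_y\|_{L^\infty}\|w\|_{H^j}+\|B_y\|_{H^j}\|w\|_{L^\infty}\big). \]
As $B$ is real, \eqref{eq_w} gives $\big|\frac{d}{dt}\|w\|_{H^j}^2\big|\le C(1+\|w\|_{H^j}^2)$.
The claim follows by induction on $j$.
\end{proof}

\section{Bilinear and $L^4$ estimates}\label{sec:linear}

In this section all functions $f,f_1,f_2,\phi$ belong to $C^1(I;H^\infty)$.
For a bounded real function $\beta(t,y)$, smooth in $y$, we put
\[ L_\beta:=\p_t+\beta\p_y+\tfrac12\beta_y-i\p_y^2,\qquad [f]_\beta^2:=\|f\|_{L^\infty L^2}^2+\|\bar fL_\beta f\|_{L^1_{t,y}}. \]
We abbreviate $L:=L_B=\cS+\frac12B_y$, and use the spaces and norm
\[ Y:=L^\infty L^2\cap L^4_{t,y},\qquad Y':=L^1L^2+L^{4/3}_{t,y},\qquad \|f\|_X:=\|f\|_Y+\|Lf\|_{Y'}. \]
Note that $Y$ is the dual of $Y'$. The identity
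\begin{equation}\label{mass}
\p_t|f|^2+\p_y\big(2\im(\bar ff_y)+\beta|f|^2\big)=2\re(\bar fL_\beta f)
\end{equation}
implies, for any $t_0\in I$,
\begin{equation}\label{L2}
[f]_\beta^2\le\|f(t_0)\|_{L^2}^2+3\|\bar fL_\beta f\|_{L^1_{t,y}}.
\end{equation}

\subsection{Bilinear estimates}
The first lemma uses an interaction functional of the kind introduced by Bony \cite{B87}.
For Schr\"odinger equations, see \cite{PV09,IT23}.
It requires no regularity of the transport coefficients.

\begin{lem}\label{lem:bony}
Let $\xi_0\in\R$ and $d>0$. Suppose that $f_1$ and $f_2$ have spatial Fourier supports in $[\xi_0+d,\infty)$ and $(-\infty,\xi_0]$ respectively, and that $|\beta_1-\beta_2|\le d$. Then
\[ \|f_1f_2\|_{L^2_{t,y}}\lec d^{-1/2}[f_1]_{\beta_1}[f_2]_{\beta_2}. \]
\end{lem}

\begin{proof}
Let $h:=f_1\bar f_2$ and $\mathcal I(t):=\iint_{y>y'}|f_1(t,y)|^2|f_2(t,y')|^2dy\,dy'$. By \eqref{mass},
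\[ \frac{d\mathcal I}{dt}=2\im\int\bar hh_y\,dy+\int(\beta_1-\beta_2)|h|^2dy+r(t), \]
where $\|r\|_{L^1(I)}+\|\mathcal I\|_{L^\infty(I)}\lec[f_1]_{\beta_1}^2[f_2]_{\beta_2}^2$.
Since $\supp\hat h\subset[d,\infty)$, the first two terms add up to at least $d\|h\|_{L^2}^2$.
Now integrate in $t$.
\end{proof}

Until Proposition~\ref{prop:linear}, we make the bootstrap assumption
\begin{equation}\label{boot}
\|w\|_{L^4_{t,y}}\le1.
\end{equation}
Together with \eqref{eq_zy}--\eqref{eq_w} and \eqref{bd_A}, it gives
\begin{equation}\label{bd_X}
\|B_y\|_{L^2_{t,y}}+\|z\|_X+\|w\|_X\lec1.
\end{equation}

\begin{lem}\label{lem:dyadic}
Let $\vp\in C_c^\infty(\R)$ and $f_N:=\vp(D/N)f$. Then $[f_N]_B\lec\|f\|_X$.
If $0\notin\supp\vp$, then
\[ \sum_N\big([f_N]_B^2+\|Lf_N\|_{Y'}^2\big)\lec\|f\|_X^2. \]
\end{lem}

\begin{proof}
Let $p$ be a symbol with $|p^{(k)}(\xi)|\le C_k|\xi|^{-k}$ for all $k\ge0$. We claim that
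\begin{equation}\label{comm}
\|[L,p(D)]f\|_{L^{4/3}_y}\lec\|B_y\|_{L^2_y}\|f\|_{L^4_y}.
\end{equation}
This is clear for $[B_y,p(D)]f$.
The bilinear operator $(B_y,f)\mapsto[p(D),B]f_y$ has the symbol
\[ \frac{\xi_2}{\xi_1}\big(p(\xi_1+\xi_2)-p(\xi_2)\big). \]
We use the Coifman--Meyer theorem \cite{CM78}: a symbol whose derivatives of order $k$ are $O((|\xi_1|+|\xi_2|)^{-k})$, for all $k\ge0$, defines a bounded operator $L^2\times L^4\to L^{4/3}$.
Split our symbol by a smooth cutoff, homogeneous of degree zero.
On $|\xi_1|\le|\xi_2|/2$ it equals $\xi_2\int_0^1p'(\xi_2+s\xi_1)\,ds$, which is of this type.
On $|\xi_1|\ge|\xi_2|/4$ the factor $\xi_2/\xi_1$ defines a Coifman--Meyer operator $T$, and the contribution is $p(D)T(B_y,f)-T(B_y,p(D)f)$.
This proves \eqref{comm}, and hence the first assertion.

If $0\notin\supp\vp$, apply \eqref{comm} to $p(\xi)=\sum_N\pm\vp(\xi/N)$.
By Khintchine's inequality we can write $Lf_N=F_N+F_N'$ with
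\[ \|F_N\|_{L^1L^2\ell^2_N}+\|F_N'\|_{L^{4/3}_{t,y}\ell^2_N}\lec\|f\|_X. \]
We also have $\|f_N\|_{L^\infty L^2\ell^2_N}+\|f_N\|_{L^4_{t,y}\ell_N^2}\lec\|f\|_Y$.
The bound for $\|Lf_N\|_{Y'}$ follows from Minkowski's inequality.
The bound for $[f_N]_B$ follows from H\"older's inequality and \eqref{L2}.
\end{proof}

\begin{lem}\label{lem:bilinear}
Let $\vp_1,\vp_2\in C_c^\infty(\R)$ be supported in disjoint compact intervals, and let $\vp\in C_c^\infty(\R\setminus\{0\})$. Then
\begin{align}
\sum_NN\|\vp_1(D/N)f_1\cdot\vp_2(D/N)f_2\|_{L^2_{t,y}}^2&\lec\|f_1\|_X^2\|f_2\|_X^2,\label{bil}\\
\sum_NN\|z\cdot\vp(D/N)f\|_{L^2_{t,y}}^2&\lec\|f\|_X^2.\label{smoothing}
\end{align}
\end{lem}

\begin{proof}
One of the two intervals does not contain $0$, so \eqref{bil} follows from Lemmas~\ref{lem:bony} and \ref{lem:dyadic}.
For \eqref{smoothing} we may assume that $\vp$ is supported on one side of the origin.
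Choose $\vp_2$ equal to $1$ near $0$ and with small support.
The contribution of $\vp_2(D/N)z$ is bounded by \eqref{bil} and \eqref{bd_X}.
The remaining part of $z$ has $L^4_{t,y}$ norm $O(N^{-1}\|q\|_{L^4_{t,y}})=O(N^{-1})$, and H\"older's inequality applies.
\end{proof}

\subsection{The $L^4$ estimate}
At frequency $N$ the term $B\p_y$ has size $N$, so it cannot be treated as a perturbation.
We keep in the operator the part of $B$ that is generated by low frequencies of $w$.

Let $N>N_0$, where $N_0\ge64$ is a large constant. Put
\[ w_\lo:=P_{\le N/64}w,\qquad w_\hi:=w-w_\lo,\qquad \mu:=|w_\lo|^2. \]
We split $B_y=\mu_1+\mu_2$ in the ratio $|w_\lo|^2:|w_\hi|^2$, with $\mu_1=\mu_2=0$ where both vanish.
By \eqref{bd_B} and \eqref{smoothing},
\begin{equation}\label{split}
|\mu_1|\lec\mu,\qquad \|\mu_2\|_{L^1_{t,y}}\lec\|zw_\hi\|_{L^2_{t,y}}^2\lec N^{-1}.
\end{equation}
Define
\[ \ti B:=P_{\le N/64}\p_y^{-1}\mu_1,\qquad \ti L:=L_{\ti B}. \]
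Then $\ti B$ is real, $|\ti B|\lec1$, and $\ti B$ has frequencies $|\xi|\le N/32$.
The equation $\ti L\phi=0$ has a unitary propagator $U(t,s)$, which preserves $H^\infty$.
Let $\Pi$ be a smooth cutoff at scale $N$, equal to $1$ on $N/3\le|\xi|\le3N$ and supported in $N/4\le|\xi|\le4N$.

\begin{lem}\label{lem:L4}
If $\ti L\phi=0$ and $\|\phi(t)\|_{L^2}=1$, then $\|\Pi\phi\|_{L^4_{t,y}}\lec|I|^{1/8}$.
\end{lem}

\begin{proof}
\emph{Step 1: pointwise bounds.}
Let $M\le N$ and $k_M(y):=M(1+M|y|)^{-2}$. Then
\[ k_N\le\tfrac NMk_M,\qquad k_M*k_N\lec k_M,\qquad k_M(y-h)\le(1+M|h|)^2k_M(y). \]
Since $|\ti B_y|\lec k_N*\mu$, we deduce
\begin{equation}\label{osc}
M|\ti B(y)-\ti B(y-h)|+\tfrac MN(k_N*\mu)(y-h)\lec(1+M|h|)^2(k_M*\mu)(y).
\end{equation}
For $\chi\in C_c^\infty(\R)$ and $j\in\mathbb Z$, let $\chi_j:=\chi(D/M-j)$. Its kernel is $Me^{ijMh}\check\chi(Mh)$.
Periodization and Parseval's identity give, for any function $H$,
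\[ \sum_j\Big|\int e^{ijMh}H(h)M\,dh\Big|^2\lec\int(1+M|h|)^2|H(h)|^2M\,dh. \]
Taking $H(h)=\check\chi(Mh)\Psi(y-h)$, we get
\begin{equation}\label{sq1}
\sum_j|\chi_j\Psi(y)|^2\lec\int(1+M|h|)^{-6}|\Psi(y-h)|^2M\,dh\le(k_M*|\Psi|^2)(y).
\end{equation}
Suppose next that $\Psi$ has frequencies $|\xi|\le16N$, so that $|\Psi_y|^2\lec N^2k_N*|\Psi|^2$. We take
\[ H(h)=\check\chi(Mh)\Big[\big(\ti B(y)-\ti B(y-h)\big)\Psi_y(y-h)+\tfrac12\big(\ti B_y(y)-\ti B_y(y-h)\big)\Psi(y-h)\Big] \]
and use \eqref{osc}. This gives
\begin{equation}\label{sq2}
\Big(\sum_j\big|[\ti L,\chi_j]\Psi\big|^2\Big)^{1/2}\lec\frac NM(k_M*\mu)\big(k_M*|\Psi|^2\big)^{1/2}.
\end{equation}

\emph{Step 2: interaction with $w_\lo$.}
Let $Q=Q_++Q_-$ be a smooth cutoff at scale $N$, equal to $1$ on $N/5\le|\xi|\le5N$, with $Q_\pm$ supported in $N/8\le\pm\xi\le6N$. We claim that
\begin{equation}\label{transv}
\Xi_\pm:=\sup_{h\in\R}\|w_\lo(\cdot+h)\,Q_\pm\phi\|_{L^2_{t,y}}\lec N^{-1/2}.
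\end{equation}
These quantities are clearly finite.
We have $\ti LQ_\pm\phi=[\ti L,Q_\pm]P_{\le8N}\phi$.
Hence \eqref{sq2}, with $M=N$ and $j=0$, gives $|\ti LQ_\pm\phi|\lec N^{1/2}k_N*\mu$.
By \eqref{L2} and the Cauchy--Schwarz inequality,
\[ [Q_\pm\phi]_{\ti B}^2\lec1+N^{1/2}\Xi_\pm\|w_\lo\|_{L^2_{t,y}}\lec1+N^{1/2}\Xi_\pm. \]
Apply Lemma~\ref{lem:bony} with $d=N/16$ to $Q_\pm\phi$ and $w_\lo(\cdot+h)$, with the coefficients $\ti B$ and $B(\cdot+h)$.
This is allowed if $N_0$ is large.
Since $[w_\lo]_B\lec1$ by Lemma~\ref{lem:dyadic}, we obtain $N\Xi_\pm^2\lec1+N^{1/2}\Xi_\pm$, and \eqref{transv} follows.

\emph{Step 3: decomposition into intervals.}
Put $\psi:=\Pi\phi=\Pi Q\phi$. Then $\ti L\psi=[\ti L,\Pi]Q\phi$, so \eqref{sq2} with $M=N$ gives
\[ |\psi|^2\lec k_N*|Q\phi|^2,\qquad |\ti L\psi|\lec(k_N*\mu)\big(k_N*|Q\phi|^2\big)^{1/2}. \]
Choose $\chi$ supported in $[-1,1]$ with $\sum_j\chi(\cdot-j)=1$. For $M\le N$, let $\psi_j:=\chi_j\psi$, so that
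\[ \ti L\psi_j=[\ti L,\chi_j]\psi+\chi_j\ti L\psi. \]
We use \eqref{sq2} for the first term, and \eqref{sq1} with \eqref{osc} for the second. The result is
\[ \sum_j|\psi_j||\ti L\psi_j|\lec\frac NM(k_M*\mu)\big(k_M*|Q\phi|^2\big). \]
By \eqref{transv}, the integral of the right-hand side over $I\times\R$ is $O(1/M)$.
Therefore \eqref{L2} yields $\sum_j[\psi_j]_{\ti B}^2\lec1$.

Only pairs with $6\le|j-j'|\le34$ contribute to $P_{16M}|\psi|^2=\sum_{j,j'}P_{16M}(\psi_j\bar\psi_{j'})$.
For these pairs Lemma~\ref{lem:bony} applies with $d=M$ and $\beta_1=\beta_2=\ti B$. Hence
\[ \big\|P_{16M}|\psi|^2\big\|_{L^2_{t,y}}\lec M^{-1/2}. \]
For $M>N$ the left-hand side vanishes.
By Bernstein's inequality, we also have $\|P_{\le8M_0}|\psi|^2\|_{L^2_{t,y}}\lec|I|^{1/2}M_0^{1/2}$.
Choosing $M_0\sim|I|^{-1/2}$ and summing over $M\ge M_0$, we conclude that $\||\psi|^2\|_{L^2_{t,y}}\lec|I|^{1/4}$.
\end{proof}

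We can now remove the bootstrap assumption.

\begin{prop}\label{prop:linear}
There is $\tau_0=\tau_0(R)>0$ with the following property.
If \eqref{standing} holds and $|I|\le\tau_0$, then \eqref{boot} holds, $\|w\|_{L^4_{t,y}}\lec|I|^{1/8}$, and
\begin{equation}\label{linear}
\|f\|_X\lec\|f(t_0)\|_{L^2}+\|Lf\|_{Y'}\qquad(t_0\in I).
\end{equation}
\end{prop}

\begin{proof}
Assuming \eqref{boot}, we first show that
\begin{equation}\label{L4}
\|f\|_{L^4_{t,y}}\lec|I|^{1/8}\|f\|_X.
\end{equation}
For $P_{\le N_0}f$ this follows from Bernstein's inequality.
Let $N>N_0$ and $f_N:=P_Nf$. We have
\[ B-\ti B=(1-P_{\le N/64})B+P_{\le N/64}\p_y^{-1}\mu_2=:B_1+B_2. \]
Here $N|B_1|+|\p_yB_1|\lec\cM B_y$, and by \eqref{split},
\[ N\|B_2\|_{L^1L^\infty}+\|\p_yB_2\|_{L^1L^\infty}\lec1. \]
The contribution of $B_1$ to $(L-\ti L)f_N$ is therefore bounded in $L^{4/3}_{t,y}\ell^2_N$ by a constant times $\|B_y\|_{L^2_{t,y}}\|f\|_{L^4_{t,y}}$.
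The contribution of $B_2$ is $O(\|f_N\|_{L^\infty L^2})$ in $L^1L^2$.
With Lemma~\ref{lem:dyadic}, we get
\begin{equation}\label{frozen}
\sum_{N>N_0}\|\ti Lf_N\|_{Y'}^2\lec\|f\|_X^2,
\end{equation}
where $\ti L$ depends on $N$.

Since $\Pi f_N=f_N$ and $\Pi\ti Lf_N=\ti Lf_N$, Duhamel's formula from the left endpoint $t_1$ of $I$ reads
\[ f_N(t)=\Pi U(t,t_1)f_N(t_1)+\int_{t_1}^t\Pi U(t,s)\Pi\,\ti Lf_N(s)\,ds. \]
By Lemma~\ref{lem:L4} and duality, the operator $F\mapsto\int_I\Pi U(t,s)\Pi F(s)\,ds$ maps $L^{4/3}_{t,y}$ to $L^4_{t,y}$ with norm $O(|I|^{1/4})$.
The Christ--Kiselev lemma \cite{CK01} states that an integral operator bounded from $L^p_t$ to $L^r_t$, with $p<r$ and values in Banach spaces, remains bounded with comparable norm when its kernel is restricted to $s<t$.
Using this for the $L^{4/3}_{t,y}$ part of $\ti Lf_N$, and Minkowski's inequality for the $L^1L^2$ part, we find
\[ \|f_N\|_{L^4_{t,y}}\lec|I|^{1/8}\big(\|f_N(t_1)\|_{L^2}+\|\ti Lf_N\|_{Y'}\big). \]
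Now \eqref{L4} follows from \eqref{frozen} and the Littlewood--Paley inequality.

By \eqref{L4} and \eqref{bd_X}, the assumption \eqref{boot} implies $\|w\|_{L^4_{t,y}}\lec|I|^{1/8}$.
If $\tau_0$ is small, this is at most $1/2$.
Continuity with respect to the endpoint of $I$ then shows that \eqref{boot} holds whenever $|I|\le\tau_0$.
Finally, \eqref{L2} and \eqref{L4} give
\[ \|f\|_X\lec\|f(t_0)\|_{L^2}+\|Lf\|_{Y'}+\|Lf\|_{Y'}^{1/2}\|f\|_X^{1/2}+\tau_0^{1/8}\|f\|_X. \]
This yields \eqref{linear} after decreasing $\tau_0$.
\end{proof}

\section{Normal form reduction and multilinear estimates}\label{sec:multi}

\subsection{The linearized equation}
Let $Z\in C^1(I;H^\infty)$ solve the linearization of \eqref{eq_z} at $z$, in the variables $(t,x)$.
The corresponding variations of $y$, and of $z$ at fixed $y$, are
\[ \dot y:=\p_y^{-1}\big[b\re(\bar zZ)\big],\qquad v:=Z-\dot yq. \]
We also have $\p_y(\dot y/\sigma)=\sigma^{-1}b\re(\bar zv)$.
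Thus $\|\dot y\|_{L^\infty_y}$ is bounded by a constant times either $\|Z\|_{L^2}$ or $\|v\|_{L^2}$, and
\begin{equation}\label{Zv}
\|v(t)\|_{L^2}\sim\|Z(t)\|_{L^2}.
\end{equation}

The function $z+\ep Z$ solves \eqref{eq_z} up to an error $O(\ep^2)$ in $H^\infty$.
We repeat the derivation of \eqref{eq_zy} for this function and differentiate at $\ep=0$. This gives
\begin{gather}
\cS v=2i\Theta_yv_y+ibzq\bar v_y-\dot Bq+O\big((1+|q|^2)|v|\big),\label{eq_v}\\
\dot B=\p_y^{-1}\big[2\lambda\im(\bar z^2qv_y)+O(|q|^2|v|)\big].\label{dotB}
\end{gather}
Note that $\dot B$ is real.

\subsection{Normal form reduction}
By \eqref{conj}, the gauge transform removes $2i\Theta_yv_y$ from \eqref{eq_v}, but it leaves the term $ibz(q\bar v_y-\bar q_yv)$.
This term still contains a derivative, but it is non-resonant.
Indeed, if $\bar q$ and $v$ have frequencies $\xi_1$ and $\xi_2$, the phase in $\bar q_yv$ is
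\[ (\xi_1+\xi_2)^2+\xi_1^2-\xi_2^2=2\xi_1(\xi_1+\xi_2). \]
An integration by parts in $t$ therefore produces a boundary term of the form $\p_y^{-1}(\bar qv)$, and similarly for $q\bar v_y$.
Taking the variable coefficients into account, we are led to define
\begin{equation}\label{def_m}
m:=\sigma^{-1}\p_y^{-1}\big[\sigma b\im(\bar qv)\big],\qquad v_1:=v-izm,\qquad \om:=e^\Theta v_1.
\end{equation}
The function $m$ is real. Since $\sigma_y=\sigma b\re(\bar qz)$, we have
\begin{equation}\label{m_y}
m_y=b\im(\bar qv_1).
\end{equation}
By \eqref{def_m} and \eqref{m_y}, $\|m\|_{L^\infty_y}$ is bounded by a constant times either $\|v\|_{L^2}$ or $\|\om\|_{L^2}$.
Hence, with $\Omega:=|\om|+|z||m|$,
\begin{equation}\label{vom}
\|\om(t)\|_{L^2}\sim\|v(t)\|_{L^2},\qquad |v|\lec\Omega,\qquad \|m\|_{L^\infty_{t,y}}+\|\Omega\|_Y\lec\|\om\|_Y.
\end{equation}
In what follows, $c_j$ ($j=1,2$) denotes any function satisfying $|c_j|\lec|z|^j$ and $|\p_yc_j|\lec|w|$.

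\begin{lem}\label{lem:NF}
We have
\begin{equation}\label{eq_om}
L\om=-w\,\p_y^{-1}\cQ_1-ie^\Theta\sigma^{-1}z\,\p_y^{-1}\cQ_2+O\big((1+|w|^2+|A|)\Omega\big).
\end{equation}
Here $\cQ_1$ is a finite sum of terms of the forms
\[ c_2w^*\om_y^*,\qquad O(|w|^2\Omega), \]
and $\cQ_2$ is a finite sum of terms of the forms
\[ c_1w^*w^*\om_y^*,\qquad c_1w^*w_y^*\om^*,\qquad c_2m\,w^*w_y^*,\qquad O\big((1+|w|^2)|w|\Omega\big). \]
\end{lem}

\begin{proof}
We start from
\[ \p_y\cD(\sigma m)=\cD\big[\sigma b\im(\bar qv)\big]+O(|q|^3|v|) \]
and substitute \eqref{eq_zy}, \eqref{eq_q} and \eqref{eq_v}.
The term containing $\dot B$ drops out, since $\im(\bar q\dot Bq)=0$.
The second derivatives of $q$ and $v$ combine into
\[ \sigma b\im\big(i\bar qv_{yy}-i\bar q_{yy}v\big)=\sigma b\,\p_y\re(\bar qv_y-\bar q_yv). \]
Therefore
\[ \cD(\sigma m)=\sigma b\re(\bar qv_y-\bar q_yv)+\p_y^{-1}\cQ_2, \]
where $\cQ_2$ is a finite sum of terms
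\[ c_1q^*q^*v_y^*,\qquad c_1q^*q_y^*v^*,\qquad O\big((1+|q|^2)|q||v|\big). \]
The coefficients do vanish at $z=0$: each comes either from a derivative of $\sigma b$, which is a function of $|z|^2$, or from the first-order terms in \eqref{eq_q} and \eqref{eq_v}.
Now substitute $q=e^{-\Theta}w$, $v=e^{-\Theta}\om+izm$, and
\begin{equation}\label{subst}
q_y=e^{-\Theta}w_y+O(|w|^2),\qquad v_y=e^{-\Theta}\om_y+O\big(|w|(|\om|+|m|)\big).
\end{equation}
This shows that $\cQ_2$ has the stated form.
By \eqref{dotB} and \eqref{subst}, so does $\cQ_1:=\p_y\dot B$.

Next, \eqref{eq_zy} gives $\cD\sigma=\sigma b\im(z\bar q_y)+O(|q|^2)$.
Since $\re(\bar q_yv_1)=\re(\bar q_yv)+m\im(z\bar q_y)$, we obtain
\[ \cD m=b\re(\bar qv_y-\bar q_yv_1)+\sigma^{-1}\p_y^{-1}\cQ_2+O(|q|^2|m|). \]
On the other hand, \eqref{m_y} gives
\[ m_{yy}=b\im(\bar qv_y+\bar q_yv_1)+O\big(|q|^2(|\om|+|m|)\big). \]
Combining the two, we find
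\[ \cS m=b(q\bar v_y-\bar q_yv_1)+\sigma^{-1}\p_y^{-1}\cQ_2+O\big(|q|^2(|\om|+|m|)\big). \]
Moreover,
\[ \cS(izm)-2i\Theta_y\p_y(izm)=iz\,\cS m+O\big((1+|q|^2)\Omega\big). \]
Subtracting this from \eqref{eq_v}, we see that the terms containing $q\bar v_y$ cancel:
\[ \cS v_1-2i\Theta_y\p_yv_1=ibz\bar q_yv_1-\dot Bq-i\sigma^{-1}z\,\p_y^{-1}\cQ_2+O\big((1+|q|^2)\Omega\big). \]
The first term on the right-hand side is cancelled in \eqref{conj} with $f=v_1$.
Since $L\om-\cS\om=O(|w|^2|\om|)$, this proves \eqref{eq_om}.
\end{proof}

\subsection{Multilinear estimates}
Since the data are large, we need a small factor in front of the terms $\cQ_1,\cQ_2$.
We obtain it by subdividing the time integral in \eqref{smoothing}.

\begin{lem}\label{lem:multi}
Let $|I|\le\tau_0$. There is a function $\zeta\ge0$ with $\int_I\zeta\,dt\lec1$ such that the following holds.
Let $J\subset I$ be a compact interval, take all norms and integrals over $J\times\R$, and put
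\[ \eta(J):=|J|^{1/8}+\Big(\int_J\zeta\,dt\Big)^{1/2}. \]
\emph{(i)} If $|c|\le|z|$, $\|c_y\|_{L^4_{t,y}}\le1$, and $(f_1,f_2,f_3)$ is a permutation of $(w,w,f)$, then
\[ \Big|\iint c\,f_1^*f_2^*\,\p_yf_3^*\,dy\,dt\Big|\lec\eta(J)\|f\|_X. \]
\emph{(ii)} If $|c|\le|z|^2$ and $\|c_y\|_{L^2_{t,y}}\le1$, then
\[ \Big|\iint c\,w^*\,\p_yf^*\,dy\,dt\Big|\lec\eta(J)\|f\|_X. \]
\end{lem}

\begin{proof}
By Proposition~\ref{prop:linear}, the results of Section~\ref{sec:linear} hold on $J$, and $\|w\|_{L^4_{t,y}}\lec\eta(J)$.

(i) Write the product as a telescoping sum over $N$, by applying $P_{\le N}$ to the three factors.
The term with $N=1$ is bounded by a constant times $\|z\|_{L^4}\|w\|_{L^4}^2\|f\|_{L^4}$.
In each of the other terms, all factors have frequencies at most $2N$, and one of them carries $P_N$.
We cut each factor into boundedly many frequency intervals and absorb $N^{-1}\p_y$ into a cutoff.
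It then remains to estimate finitely many sums of the form
\[ \sum_NN\Big|\iint c\,F_1^*F_2^*F_3^*\Big|,\qquad F_1=\vp_1(\tfrac DN)w,\quad F_2=\vp_2(\tfrac DN)w,\quad F_3=\vp_3(\tfrac DN)f. \]
The functions $\vp_j$ belong to a fixed finite family, and
\[ \supp\vp_j\subset[\xi_j-10^{-3},\xi_j+10^{-3}],\qquad \max_j|\xi_j|\ge\tfrac13. \]
We define
\[ \zeta(t):=\sum_\vp\sum_NN\|z\cdot\vp(D/N)w\|_{L^2_y}^2, \]
where $\vp$ runs over the members of this family, and of the analogous family in (ii), that are supported away from $0$.
By \eqref{smoothing}, $\int_I\zeta\lec1$.
Let $\epsilon_j=-1$ if $F_j$ is conjugated and $\epsilon_j=1$ otherwise, and put $\xi:=\sum_j\epsilon_j\xi_j$.

\emph{Case A: $|\xi|\ge10^{-2}$.}
Only frequencies of size $N$ of $c$ contribute.
Thus $Nc$ may be replaced by $\vp(D/N)c_y$, for some $\vp\in C_c^\infty(\R\setminus\{0\})$.
We use square functions for this factor and for a factor with $|\xi_j|\ge\frac13$, and the maximal function for the other two.
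This gives the bound $\|c_y\|_{L^4}\|w\|_{L^4}^2\|f\|_{L^4}$.

\emph{Case B: $|\xi|<10^{-2}$.}
We claim that there is a permutation $(j,k)$ of $(1,2)$ such that
\begin{equation}\label{pairing}
|\xi_j|\ge10^{-2},\qquad |\xi_k-\xi_3|\ge10^{-2}.
\end{equation}
By symmetry, assume $|\xi_1|\ge|\xi_2|$.
Then $|\xi_3|\le2|\xi_1|+0.01$, so $|\xi_1|\ge0.16$.
If $|\xi_2-\xi_3|\ge0.01$, take $j=1$.
Otherwise we must have $\epsilon_2=\epsilon_3$, and $\big||\xi_1|-2|\xi_2|\big|\le0.02$.
In that case $|\xi_2|\ge0.07$ and $|\xi_1-\xi_3|\ge0.04$, so we can take $j=2$.

By \eqref{pairing}, \eqref{bil} and $|c|\le|z|$, the sum is at most
\[ \sum_NN^{1/2}\|zF_j\|_{L^2_{t,y}}\cdot N^{1/2}\|F_kF_3\|_{L^2_{t,y}}\lec\eta(J)\|f\|_X. \]

(ii) We use the same decomposition with two factors, $F_1=\vp_1(D/N)w$ and $F_2=\vp_2(D/N)f$.
The term with $N=1$ and Case A are bounded by a constant times
\[ \big(\|z\|_{L^4}^2+\|c_y\|_{L^2}\big)\|w\|_{L^4}\|f\|_{L^4}. \]
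In Case B both $|\xi_1|$ and $|\xi_2|$ exceed $0.3$.
The sum is then at most $\sum_NN\|zF_1\|_{L^2_{t,y}}\|zF_2\|_{L^2_{t,y}}$, and \eqref{smoothing} applies.
\end{proof}

\subsection{Conclusion}
We collect the estimates in the original variables.

\begin{prop}\label{prop}
Let $u$ be a smooth solution satisfying \eqref{standing}.
Then $\|u_x\|_{L^4(I\times\R)}\lec1$, and every $Z\in C^1(I;H^\infty)$ solving the linearization of \eqref{eq_z} at $z$ satisfies
\begin{equation}\label{main}
\|Z\|_{C_IL^2}\lec\|Z(t_0)\|_{L^2}\qquad(t_0\in I).
\end{equation}
Moreover, for each $k\ge2$ the norm $\|u\|_{C_IH^k}$ is bounded in terms of $k$, $R$ and $\|u(t_0)\|_{H^k}$.
\end{prop}

\begin{proof}
By subdivision we may assume that $|I|\le\tau_0$.
The first assertion then follows from Proposition~\ref{prop:linear}, since $|u_x|\sim|w|$.
We claim that on every compact interval $J\subset I$,
\begin{equation}\label{small}
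\|L\om\|_{Y'}\lec\eta(J)\|\om\|_X.
\end{equation}
The last term in \eqref{eq_om} obeys this bound by \eqref{bd_A} and \eqref{vom}.
We test the other two terms against $\phi$ with $\|\phi\|_Y\le1$.
By Fubini's theorem this gives $\iint\cQ_1\Phi_1$ and $\iint\cQ_2\Phi_2$, up to constant factors, where
\[ \Phi_1:=\int_y^\infty w\bar\phi\,dy',\qquad \Phi_2:=\int_y^\infty e^\Theta\sigma^{-1}z\bar\phi\,dy'. \]
These functions satisfy
\[ \|\Phi_1\|_{L^\infty_{t,y}}+\|\Phi_2\|_{L^\infty_{t,y}}+\|\p_y\Phi_1\|_{L^2_{t,y}}+\|\p_y\Phi_2\|_{L^2_{t,y}\cap L^4_{t,y}}\lec1. \]
By H\"older's inequality, the $O(\cdot)$ terms in $\cQ_1$ and $\cQ_2$ have $L^1_{t,y}$ norm at most a constant times $\eta(J)\|\om\|_Y$.
For the remaining terms we use Lemma~\ref{lem:multi}, as follows.
\begin{itemize}
\item For $c_2w^*\om_y^*$, use (ii) with $c=c_2\Phi_1$ and $f=\om$.
\item For $c_1w^*w^*\om_y^*$ and $c_1w^*w_y^*\om^*$, use (i) with $c=c_1\Phi_2$ and $f=\om$.
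\item For $c_2m\,w^*w_y^*$, use (ii) with $c=c_2m\Phi_2$ and $f=w$. Here \eqref{m_y} and \eqref{vom} give $|c|\lec|z|^2\|\om\|_Y$ and $\|c_y\|_{L^2_{t,y}}\lec\|\om\|_Y$.
\end{itemize}
This proves \eqref{small}.

Since $\int_I\zeta\lec1$, we can divide $I$ into $O(1)$ intervals $J$ on which $\eta(J)$ is below any fixed small constant.
On each of them, \eqref{linear} and \eqref{small} give $\|\om\|_X\lec\|\om(t)\|_{L^2}$ for every $t\in J$.
Iterating, and using \eqref{Zv} and \eqref{vom}, we obtain \eqref{main}.

Finally, $Z=z_t$ solves the linearized equation, so $\|z_t\|_{C_IL^2}\lec\|z_t(t_0)\|_{L^2}$.
By \eqref{eq_z},
\[ \|z_{xx}\|_{L^2}\lec1+\|z_t\|_{L^2}+\|z_x\|_{L^4}^2\lec1+\|z_t\|_{L^2}+\|z_{xx}\|_{L^2}^{1/2}. \]
This bounds $u$ in $H^2$, and Lemma~\ref{lem:high} gives the higher norms.
\end{proof}

\section{Proof of Theorems~\ref{thm:local} and \ref{thm:global}}\label{sec:proof}

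Let $\mathcal B_R$ be the closed ball of radius $R$ in $H^1$.

\subsection*{Smooth data}
Let $u_0\in\mathcal B_R\cap H^\infty$, so that $\|u_0\|_{L^\infty}\le R$.
As long as $\|u(t)\|_{L^\infty}\le R+1$, the conservation laws and \eqref{kinetic} give $\|u(t)\|_{H^1}\le R'$ for some $R'=R'(R)\ge R$.
The equation then gives $\|u_t\|_{H^{-1}}\le C(R)$, and by interpolation
\[ \|u(t)-u_0\|_{L^\infty}\le C(R)|t|^{1/4}. \]
Hence there is $T_0(R)\in(0,\frac12]$ such that $u(t)\in\mathcal B_{R'}$ for $|t|\le T_0(R)$, as long as the solution exists.
By Proposition~\ref{prop} and Lemma~\ref{lem:smooth}(i), it exists on all of $I:=[-T_0(R),T_0(R)]$.
We write $u(t)=S_tu_0$.

Take another datum $\ti u_0\in\mathcal B_R\cap H^\infty$.
For $0\le s\le1$, let $z^s$ be the solution of \eqref{eq_z} corresponding to $(1-s)u_0+s\ti u_0\in\mathcal B_R$.
These solutions are uniformly bounded in every $C_IH^k$, by Proposition~\ref{prop}.
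By Lemma~\ref{lem:smooth}(ii) and the equation, the map $s\mapsto z^s$ is therefore Lipschitz into $C^1(I;H^k)$ for every $k$.
At any $s$, a subsequence of difference quotients converges, weakly at each time, to a smooth solution $Z$ of the linearized equation with $|Z(0)|\le C(R)|u_0-\ti u_0|$.
By \eqref{main}, for $\|\phi\|_{L^2}=1$ the Lipschitz function $s\mapsto\langle z^s(t),\phi\rangle$ has derivative at most $C(R)\|u_0-\ti u_0\|_{L^2}$ in modulus, almost everywhere.
Consequently,
\begin{equation}\label{Lip}
\|S_tu_0-S_t\ti u_0\|_{L^2}\le C(R)\|u_0-\ti u_0\|_{L^2},\qquad |t|\le T_0(R).
\end{equation}

\subsection*{Existence and continuity}
By \eqref{Lip}, $S_t$ extends to a map $\mathcal B_R\to\mathcal B_{R'}$.
The extension satisfies \eqref{Lip}, conserves the mass, and is continuous in $t$ with values in $L^2$.
Put $T:=\min\{T_0(R),T_0(R')\}$.
By density, $S_{-t}S_tu_0=u_0$ for $u_0\in\mathcal B_R$ and $|t|\le T$.

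Suppose that a sequence $u_n$ is bounded in $H^1$ and converges to $u$ in $L^2$.
Then it converges uniformly, and weakly in $H^1$.
The kinetic part of $E$ is a quadratic form in $u_x$, with coefficients depending smoothly on $u$, and it is positive definite by \eqref{kinetic}.
It follows that
\begin{equation}\label{lsc}
E(u_n)-E(u)\ge c\|\p_x(u_n-u)\|_{L^2}^2+o(1)
\end{equation}
for some $c>0$.
Approximating $u_0$ in $H^1$ by smooth data, we deduce $E(S_tu_0)\le E(u_0)$.
The same inequality for $S_{-t}$ on $\mathcal B_{R'}$ shows that $E(S_tu_0)=E(u_0)$.

Now let $u_{0,n}\to u_0$ in $H^1$ within $\mathcal B_R$, and let $t_n\to t$.
Then $S_{t_n}u_{0,n}\to S_tu_0$ in $L^2$, and the energies converge.
By \eqref{lsc} the convergence holds in $H^1$.
Thus $u_0\mapsto(S_tu_0)_{|t|\le T}$ is continuous from $\mathcal B_R$ to $C([-T,T];H^1)$.
We can therefore pass to the limit in \eqref{QS}, so $u(t):=S_tu_0$ is a solution.
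The bound on $u_x$ in $L^4_{t,x}$ is inherited from Proposition~\ref{prop} by weak lower semicontinuity.

\subsection*{Uniqueness}
Let $u$ be any solution in $C([0,t];H^1)$ with $u_x\in L^2_tL^4_x$, and choose $R$ such that $u$ takes values in $\mathcal B_R$.
By iteration and time reversal, it suffices to show that $u(t)=S_tu(0)$ when $0<t\le T$.
Write \eqref{QS} as
\[ u_t=\mathcal N(u):=\p_x\big(\mathcal A(u)u_x\big)+\mathcal C(u)(u_x,u_x)+ig(|u|^2)u, \]
where $\mathcal A(u)$ is real-linear, $\mathcal C(u)$ is real-bilinear, and both depend smoothly on $u$.
Let $\chi_\ep$ be an even, nonnegative, compactly supported mollifier in $x$, and put
\[ u^\ep:=\chi_\ep*u,\qquad e^\ep:=\p_tu^\ep-\mathcal N(u^\ep). \]
Then $u^\ep\in C^1([0,t];H^\infty)$, and $u^\ep$ takes values in $\mathcal B_R$.

We claim that $e^\ep\to0$ in $L^1_tL^2_x$.
Fix a time at which $u_x\in L^4$.
The last two terms of $\mathcal N$ contribute $O(1+\|u_x\|_{L^4}^2)$ to $\|e^\ep\|_{L^2}$, and this contribution tends to $0$.
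The first term contributes
\[ \int\chi_\ep'(x-x')\big[\mathcal A(u(x'))-\mathcal A(u^\ep(x))\big]u_x(x')\,dx'-\p_x\big[\mathcal A(u^\ep)\big]u^\ep_x. \]
This is $O((\cM u_x)^2)$ pointwise.
It tends to $0$ at every Lebesgue point of $u_x$, because $\int h\chi_\ep'(h)\,dh=-1$.
The claim follows by dominated convergence in $x$ and then in time.

We conclude with the error formula for Lipschitz semigroups (cf.\ \cite{Br00}).
The function $s\mapsto S_{t-s}u^\ep(s)$ is continuous in $L^2$.
By \eqref{Lip} on $\mathcal B_{R'}$, as $\tau\downarrow0$,
\begin{align*}
\|S_{t-s-\tau}u^\ep(s+\tau)-S_{t-s}u^\ep(s)\|_{L^2}&\le C\|u^\ep(s+\tau)-S_\tau u^\ep(s)\|_{L^2}\\
&=C\tau\|e^\ep(s)\|_{L^2}+o(\tau).
\end{align*}
Since $\|e^\ep(s)\|_{L^2}$ is continuous in $s$, this implies
\[ \|u^\ep(t)-S_tu^\ep(0)\|_{L^2}\le C\|e^\ep\|_{L^1_tL^2_x}. \]
Letting $\ep\to0$, we get $u(t)=S_tu(0)$.
The proof of Theorem~\ref{thm:local} is complete.

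\subsection*{Global existence}
Assume \eqref{coercive}.
Let $e:=|u_x|^2+\frac12K\rho_x^2$, $\mathfrak m:=\|u_0\|_{L^2}^2$, and $\alpha_*:=\alpha(\|u(t)\|_{L^\infty}^2)$.
Since $\rho e\ge\frac14a^2\rho_x^2$, we have
\[ \alpha_*\le\frac12\int a|\rho_x|\,dx\le\mathfrak m^{1/2}\Big(\int e\,dx\Big)^{1/2}. \]
By \eqref{coercive}, for each $\ep>0$ there is $C_\ep$ with $G(\rho)\le\rho\,(C_\ep+\ep\alpha(\rho)^2)$ for all $\rho\ge0$. Therefore
\[ \alpha_*^2\le\mathfrak m\Big(E(u_0)+\int G\,dx\Big)\le\mathfrak mE(u_0)+\mathfrak m^2(C_\ep+\ep\alpha_*^2). \]
Taking $\ep$ small, we obtain a bound on $\alpha_*$, and hence on $\|u(t)\|_{L^\infty}$, that is independent of $t$.
The conservation laws and \eqref{kinetic} then bound $\|u(t)\|_{H^1}$.
Thus Theorem~\ref{thm:local} can be iterated with a fixed time step, which proves Theorem~\ref{thm:global}.

\end{document}
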